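# Donaldson's iteration, operator scaling, and stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit of Donaldson's iteration for balanced embeddings on an arbitrary projective cycle, with no stability assumption. Modulo unitary transformations it converges to a unique self-similar cycle, obtained from the original one by a canonical two-step degeneration. The proof combines an entropy inequality with the method by which Chen, Sun and Wang studied the Kähler–Ricci flow. It also shows that the operator Sinkhorn algorithm converges on every input, and finds the Harder–Narasimhan filtration in polynomially many steps. This answers a question of Garg and Oliveira.

**Contents**

1. Introduction
2. Finite dimensional results
3. Asymptotics of Donaldson's iteration
4. The Sinkhorn iteration and stability

## 1. Introduction

Let $X\subset\mathbb P^{N-1}$ be a complex projective variety of dimension $n$ and degree $d$, not contained in a hyperplane. Let $\omega$ be the Fubini–Study form of degree one. One calls $X$ *balanced* if the matrix

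$$M(X)=\frac Nd\int_X\frac{zz^*}{|z|^2}\,\omega^n \tag{1.1}$$

is the identity. By work of Zhang [Zh] and Luo [Lu], a linear transformation can make $X$ balanced exactly when $X$ is Chow polystable. Donaldson [Do] proposed to find the balanced position by iterating the map

$$T(X)=M(X)^{-1/2}X. \tag{1.2}$$

For a complete linear system this is his map $\mathrm{Hilb}\circ\mathrm{FS}$, written in an orthonormal basis. Convergence in the presence of a balanced embedding is due to Donaldson and to Sano [Sa], and Seyyedali [Se] has recently treated balanced manifolds with continuous automorphisms. Sano and Tipler [ST] studied metrics which the iteration moves by an automorphism. To our knowledge, the limit on a general unstable variety has not been determined.

The same question arises in complexity theory. Given matrices $A_1,\dots,A_m$, the *operator Sinkhorn algorithm* of Gurvits [Gu] alternately normalizes $\sum A_iA_i^*$ and $\sum A_i^*A_i$. It underlies the polynomial time algorithm for noncommutative rank in [GGOW]. Garg and Oliveira [GO] asked for its asymptotic behaviour on inputs which cannot be scaled.

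For the classical iteration on nonnegative matrices the answer is known [GR, Aa, HHS]. For operators, the closest results that we know concern other algorithms. Franks, Soma and Goemans [FSG] find shrunk subspaces by a modified iteration, and Hirai and Sakabe [HS] describe the limit of gradient descent. For the continuous moment map flow the corresponding picture is well understood [GRS, La].

We now fix notation. Formulas (1.1) and (1.2) make sense for every effective cycle $X$ whose support spans $\mathbb P^{N-1}$. Convergence of cycles is understood in the Chow variety. Write

$$X_k=T^k(X)=g_kX,\qquad g_k=M(X_{k-1})^{-1/2}\cdots M(X_0)^{-1/2}.$$

A diagonalizable matrix $\xi$ with real eigenvalues defines a filtration $\mathcal F$ of $\mathbb C^N$. Its term of level $a$ is the sum of the eigenspaces with eigenvalue at most $a$. Let $w(X,\mathcal F)$ be the normalized Chow weight, defined in Section 2. Chow semistability means that $w(X,\mathcal F)\ge N^{-1}\operatorname{tr}\xi$ for all $\mathcal F$. Put

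$$S(X)=\tfrac1N\operatorname{tr}\big(M(X)\log M(X)\big),\qquad h(X,\mathcal F)=-w(X,\mathcal F)-\log\big(\tfrac1N\operatorname{tr}e^{-\xi}\big). \tag{1.3}$$

**Theorem 1.1.** *Let $X$ be an effective cycle whose support spans $\mathbb P^{N-1}$.*

1. *Modulo $U(N)$, the sequence $X_k$ converges to a cycle $X_\infty$. The matrix $M(X_\infty)$ is positive definite, and all its real powers preserve $X_\infty$. The $U(N)$-orbit of $X_\infty$ depends only on the $GL(N)$-orbit of $X$. The limit is balanced if and only if $X$ is Chow semistable.*
2. *The limit $\lim k^{-1}\log|g_kz|^2$ exists for all $z\neq0$, and its sublevel sets form a filtration $\mathcal F_\infty$. Up to a shift of levels, $\mathcal F_\infty$ is the only maximizer of $h(X,\cdot)$, and*
$$h(X,\mathcal F_\infty)=\inf_{\gamma\in GL(N)}S(\gamma X)=S(X_\infty).$$
3. *Let $\overline X$ be the degeneration of $X$ along $\mathcal F_\infty$. In suitable coordinates, an algebraic one-parameter subgroup commuting with $M(X_\infty)$ degenerates $\overline X$ to $X_\infty$.*
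4. *There is a constant $C$ such that $0\le S(X_k)-S(X_\infty)\le C/k$.*

We prove this in a general setting, which also contains operator scaling and gives our second result.

**Theorem 1.2.** *On every input for which it is defined, the operator Sinkhorn iteration converges along even steps and along odd steps. The limit is the direct sum of the stable factors of the Harder–Narasimhan quotients of the input. For integer inputs, the scaling matrices determine the Harder–Narasimhan filtration to accuracy $\varepsilon$ after a number of steps polynomial in the input size and in $\log(1/\varepsilon)$.*

The precise statement is Theorem 4.1. Theorem 1.1 also shows that the iteration finds a self-similar embedding whenever one exists.

**Corollary 1.3.** *If $T(\gamma X)=\gamma X$ for some $\gamma\in GL(N)$, then there are $\tau_k\in GL(N)$ preserving $X$ such that $(g_k\tau_k)^*(g_k\tau_k)\to\gamma^*\gamma$. For smooth $X$, the induced Kähler metrics therefore converge smoothly modulo automorphisms.*

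The main idea comes from Chen, Sun and Wang [CSW], who built on Donaldson and Sun [DS]. If an evolution of inner products is asymptotically self-similar, then a convexity argument produces growth rates, a filtration and a degeneration, even when no rate of convergence is known. This suits (1.2), since at singular cycles we only know that $M$ is continuous.

Our main task is thus to prove asymptotic self-similarity. It rests on an entropy inequality, Proposition 3.1, which uses two different convexity properties of the same energy. For nonnegative matrices that inequality is classical. The quantities (1.3) are modelled on those used for the Kähler–Ricci flow by He [He] and Dervan–Székelyhidi [DSz], and for its quantization by Hisamoto [Hi].

## 2. Finite dimensional results

The results up to Corollary 2.3 are due to [CSW, Section 2]. We include proofs in the form that we need.

Let $E=\mathbb C^N$, $G=GL(E)$ and $K=U(E)$. Let $\Lambda$ be a real diagonal matrix with distinct eigenvalues $\lambda_1>\dots>\lambda_r$. Denote its eigenspaces by $U_s$, their dimensions by $n_s$, and its centralizer in $G$ by $L$. Consider positive definite Hermitian matrices $B_k$ and their products $g_k=B_k\cdots B_1$. We assume:

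**(∗)** The eigenvalues of $B_k$, with multiplicity, converge to those of $e^\Lambda$, and $B_{k+1}-B_k\to0$.

For large $k$ the spectral projections of $B_k$ define points of $K/(K\cap L)$, and the distances between consecutive points tend to zero. Lifting them, we obtain $\kappa_k\in K$ with

$$\kappa_k^{-1}B_{k+1}\kappa_k\to e^\Lambda,\qquad \kappa_k^{-1}\kappa_{k-1}\to I. \tag{2.1}$$

In particular $B_k':=\kappa_k^{-1}B_k\kappa_{k-1}$ converges to $e^\Lambda$.

**Lemma 2.1.** *If $a$ is not an eigenvalue of $\Lambda$, there is $k_0$ such that for $k\ge k_0$ and $z\ne0$,*
$$|B_k'z|\ge e^a|z|\quad\Longrightarrow\quad |B_{k+1}'B_k'z|>e^a|B_k'z|.$$

*Proof.* Otherwise, passing to a limit gives a unit vector $z$ with $|e^\Lambda z|\ge e^a$ and $|e^{2\Lambda}z|\le e^a|e^\Lambda z|$. Then equality holds in the Cauchy–Schwarz inequality $|e^\Lambda z|^2\le|z||e^{2\Lambda}z|$. So $z$ is an eigenvector of $\Lambda$ with eigenvalue $a$, a contradiction. ∎

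**Proposition 2.2.** *There are $C_k\in G$, $k\geq0$, with $C_k\kappa_k\to I$, such that $\widetilde B_k=C_kB_kC_{k-1}^{-1}$ lies in $L$ and converges to $e^\Lambda$.*

*Proof.* Call a sequence of subspaces $W_k$ invariant if $B_k'W_{k-1}=W_k$ for all $k$. Fix $a\in(\lambda_{s+1},\lambda_s)$. Let $U^+=U_1\oplus\dots\oplus U_s$, and let $U^-$ be its orthogonal complement.

Take $k_1$ large, and let $R_k$ be the invariant sequence with $R_{k_1}=U^+$. By Lemma 2.1, its vectors grow by at least $e^a$ at every later step. So any limit $z$ of unit vectors $z_k\in R_k$ satisfies $|e^{-j\Lambda}z|\le e^{-ja}$ for all $j\ge0$. This forces $z\in U^+$, and hence $R_k\to U^+$.

Next take the invariant sequence which equals $U^-$ at a large time $l$. By Lemma 2.1, its vectors grow by less than $e^a$ at every step between $k_0$ and $l$. Letting $l\to\infty$ along a subsequence, we obtain an invariant sequence $Q_k$ whose vectors grow by at most $e^a$ at every step after $k_0$. Any limit $z$ of unit vectors in $Q_k$ satisfies $|e^{j\Lambda}z|\le e^{ja}$ for all $j\ge0$. Hence $Q_k\to U^-$.

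Now intersect the sequences converging to $U_1\oplus\dots\oplus U_s$ and to $U_s\oplus\dots\oplus U_r$. The two limits are transverse, so we get an invariant sequence $W_{k,s}\to U_s$. We have $E=\bigoplus_sW_{k,s}$ for large $k$, and therefore for all $k$. Choose $C_k'\to I$ carrying each $W_{k,s}$ onto $U_s$, and put $C_k=C_k'\kappa_k^{-1}$. ∎

We recall two facts on filtrations. Every filtration is defined by a unique Hermitian matrix, and any two matrices defining it are conjugate by an element $p\in G$ which preserves it. Also, if $p$ preserves the filtration of $\xi$, then $p_0=\lim_{t\to\infty}e^{t\xi}pe^{-t\xi}$ exists and commutes with $\xi$. For any algebraic representation $V$ of $G$ and $x\in\mathbb P(V)$, it follows that

$$\lim_{t\to\infty}e^{t\xi}px=p_0\lim_{t\to\infty}e^{t\xi}x. \tag{2.2}$$

**Corollary 2.3.**

1. *For $z\in E\setminus\{0\}$ the limit $\lim k^{-1}\log|g_kz|$ exists and is one of the $\lambda_s$. It is at most $\lambda_s$ exactly on $E_s:=C_0^{-1}(U_s\oplus\dots\oplus U_r)$.*
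2. *For $x\in\mathbb P(V)$, put $\bar x=\lim_{t\to\infty}e^{t\Lambda}C_0x$. Every limit point of $\kappa_k^{-1}g_kx$ lies in $\overline{L\bar x}$. The orbit $L\bar x$ depends only on $x$, $\Lambda$ and the flag $E_\bullet$.*

*Proof.* The product $\tilde g_k=C_kg_kC_0^{-1}=\widetilde B_k\cdots\widetilde B_1$ lies in $L$. On the eigenspace of $\Lambda$ in $V$ with eigenvalue $a$, the factors converge to the scalar $e^a$. So $\tilde g_k$ multiplies lengths there by $e^{ka+o(k)}$. Taking $V=E$ proves (1).

In general the top component of $C_0x$ dominates, so the distance from $C_kg_kx$ to $\tilde g_k\bar x$ tends to zero. The last assertion follows from (2.2). ∎

We turn to uniqueness of the limit. Let $V$ be a polynomial representation of $G$, homogeneous of degree $D$, and let $\mathcal C\subset\mathbb P(V)$ be a closed $G$-invariant subset. Let $\|\cdot\|$ be a continuous $K$-invariant function on the cone over $\mathcal C$, positive away from $0$, with $\|cv\|=|c|\|v\|$. It need not be Hermitian, but by compactness it is comparable to a $K$-invariant Hermitian norm $|\cdot|$.

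For $x=[v]\in\mathcal C$ define a function on positive definite matrices by

$$u_x(g^*g)=\frac1D\log\frac{\|gv\|^2}{\|v\|^2}.$$

It satisfies

$$u_x(g^*Hg)=u_x(g^*g)+u_{gx}(H). \tag{2.3}$$

We say that $\xi$ *fixes* $x$ if $e^{t\xi}x=x$ for all real $t$. Our first hypothesis is:

**(H1)** There is a continuous map $\rho$ from $\mathcal C$ to the nonnegative Hermitian matrices of trace one with the following property. For every $x$ and every Hermitian $\xi$, the function $f(t)=u_x(e^{t\xi})$ is convex and $f'(0)=\operatorname{tr}(\rho(x)\xi)$. If $f$ is affine on some interval, then $\xi$ fixes $x$.

By (2.3), $\rho$ is $K$-equivariant and $f'(t)=\operatorname{tr}(\rho(e^{t\xi/2}x)\xi)$.

For $\xi$ diagonalizable with real eigenvalues, let $D\,w(x,\xi)$ be the largest eigenvalue of $\xi$ on $V$ in which $v$ has a nonzero component. It depends only on $x$ and the filtration defined by $\xi$. Let $\mathcal W(x)$ be the set of weights of the diagonal torus which occur in $v$, divided by $D$. These are rational probability vectors, and $w(x,\xi)=\max_{\alpha\in\mathcal W(x)}\langle\alpha,\xi\rangle$ for diagonal $\xi$.

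For Hermitian $\xi$, the number $w(x,\xi)$ is the slope of $f$ at $+\infty$. So (H1) gives

$$\operatorname{tr}(\rho(x)\xi)\le w(x,\xi),\qquad\text{with equality if and only if $\xi$ fixes $x$.} \tag{2.4}$$

**Theorem 2.4.** *Assume (H1). Let $\theta$ be a diagonal matrix with centralizer $L$. Let $x\in\mathcal C$, and suppose that $y\in\overline{Lx}$ satisfies $\rho(y)=\theta$. Then:*

1. *$y$ is unique up to $K\cap L$;*
2. *an algebraic one-parameter subgroup of $L$ degenerates $x$ to a point of $Ly$;*
3. *$\theta\in\operatorname{conv}\mathcal W(lx)$ for every $l\in L$.*

*Proof.* Let $l\in L$ and let $\xi$ be real diagonal. The filtration of $l^{-1}\xi l$ is defined by a Hermitian matrix $\xi'$ which is conjugate to $\xi$ in $L$. By (2.4),

$$w(ly,\xi)=w(y,\xi')\ge\operatorname{tr}(\theta\xi')=\langle\theta,\xi\rangle. \tag{2.5}$$

Hence $\theta\in\operatorname{conv}\mathcal W(ly)$. If equality holds in (2.5), then $\xi'$ fixes $y$, and (2.2) shows that $\lim_{t\to\infty}e^{t\xi}ly\in Ly$.

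The entries of $\theta$ may be irrational, so we perturb them. Only finitely many polytopes are spanned by sets of normalized weights of $V$. Consider the vectors which are constant on each block of $L$ and belong to exactly the same polytopes as $\theta$. They form a nonempty set described by finitely many rational linear equations and inequalities. So this set contains a rational point $\theta'$.

A multiple of $\theta'$ is a character of $L$, by which we twist the linearization. We use the following standard facts for this linearization [MFK, Ke].

- A point $x$ is semistable if and only if $\theta'\in\operatorname{conv}\mathcal W(lx)$ for all $l\in L$.
- The semistable locus is open, and in it each orbit closure contains exactly one closed orbit.
- This closed orbit contains a point $\lim_{t\to\infty}e^{t\xi}lx$, with $l\in L$, $\xi$ integral and diagonal, and $w(lx,\xi)=\langle\theta',\xi\rangle$.

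By (2.5), $y$ is semistable. Suppose $w(ly,\xi)=\langle\theta',\xi\rangle$. Then $\theta'$ lies in the face of $\operatorname{conv}\mathcal W(ly)$ on which $\xi$ is maximal. So does $\theta$, and equality holds in (2.5). The corresponding limit thus stays in $Ly$, which shows that $Ly$ is closed in the semistable locus.

By openness $x$ is semistable, and (2) and (3) follow. Moreover any other point $y'$ as in the statement lies in $Ly$. Write $y'=\kappa e^{\xi/2}y$, with $\kappa\in K\cap L$ and $\xi\in\operatorname{Lie}L$ Hermitian. The convex function $u_y(e^{t\xi})$ has derivative $\operatorname{tr}(\theta\xi)$ at both $t=0$ and $t=1$. So $\xi$ fixes $y$, and $y'=\kappa y$. ∎

## 3. Asymptotics of Donaldson's iteration

### 3.1 A general discussion

We keep (H1) and add a second hypothesis.

**(H2)** For all $x\in\mathcal C$ and $H>0$, we have $u_x(H)\le\log\operatorname{tr}(\rho(x)H)$.

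While (H1) expresses convexity along geodesics, (H2) expresses concavity along straight lines.

Put $M(x)=N\rho(x)$, and define $S$ and $h$ by (1.3). Note that $S\ge0$, with equality only when $M=I$. When $M(x)>0$, set

$$T(x)=M(x)^{-1/2}x,\qquad \Delta(x)=-u_x\big(M(x)^{-1}\big).$$

We call $x$ *nondegenerate* if $M>0$ on the whole orbit $Gx$. We call $x$ a *soliton* if $M(x)>0$ and $\log M(x)$ fixes $x$.

**Proposition 3.1.** *If $M(x)>0$, then $\Delta(x)\le S(x)$, with equality only for solitons. If $x$ is nondegenerate, then*
$$S(Tx)\le\Delta(x)\le S(x).$$

*Proof.* Write $M=M(x)$. The function $f(t)=u_x(M^t)$ has $f(0)=0$, $f'(0)=S(x)$ and $f(-1)=-\Delta(x)$. So the first assertion follows from (H1).

Let $y=Tx$ and $M'=M(y)$. We use (H1) at $y$, then (2.3), then (H2) at $x$:

$$\begin{aligned}
S(y)\le u_y(M')&=u_x\big(M^{-1/2}M'M^{-1/2}\big)+\Delta(x)\\
&\le\log\operatorname{tr}\big(\rho(x)M^{-1/2}M'M^{-1/2}\big)+\Delta(x).
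\end{aligned}$$

The last trace is $N^{-1}\operatorname{tr}M'=1$. ∎

Fix a nondegenerate point $x$. Let $x_k=T^kx$, and let $M_k,S_k,\Delta_k$ be the values of $M,S,\Delta$ at $x_k$. Put $B_{k+1}=M_k^{-1/2}$, so that $x_k=g_kx$, and put $H_k=g_k^*g_k$. The sequence $S_k$ decreases to a limit $S_\infty\geq0$, and (2.3) gives

$$-u_x(H_k)=\sum_{j<k}\Delta_j\ \ge\ \sum_{j=1}^kS_j\ \ge\ 0. \tag{3.1}$$

**Proposition 3.2.** *The sequence $B_k$ satisfies (∗) for some $\Lambda$, and every limit point of $x_k$ is a soliton.*

*Proof.* The difficulty is that $M_k$ might approach a singular matrix. We proceed in four steps.

*Step 1: some limit point has $M>0$.* Let $\delta>0$ be the smallest eigenvalue of $\rho(x)$. By (3.1) and (H1),

$$0\ge u_x(H_k)\ge\operatorname{tr}(\rho(x)\log H_k)\ge\delta\log\lambda_{\max}(H_k)+(1-\delta)\log\lambda_{\min}(H_k).$$

Since $M_j\le N$, we have $\lambda_{\min}(H_k)\ge N^{-k}$. Therefore

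$$-\sum_{j<k}\log\det M_j=\log\det H_k\le k\,\delta^{-1}N\log N.$$

So $\det M_j$ is bounded away from zero along a subsequence.

*Step 2: every limit point $y$ with $M(y)>0$ is a soliton.* The functions $S$ and $\Delta$ are continuous at $y$, and $0\le S_k-\Delta_k\le S_k-S_{k+1}\to0$. Proposition 3.1 then applies. Since $T$ is continuous at $y$ and $Ty=y$, the sequence $x_{k+1}$ converges to $y$ along the same subsequence as $x_k$.

*Step 3: solitons have only finitely many possible spectra.* Let $y$ be a soliton. Acting by $K$, we may assume that $\rho(y)$ is diagonal. By (2.4) it lies in $\operatorname{conv}\mathcal W(y)$. Since $\log M(y)$ fixes $y$, the linear function $\langle\cdot,\log M(y)\rangle$ is constant on this polytope. Thus $\rho(y)$ is a critical point there of the strictly convex function $\alpha\mapsto\sum\alpha_i\log(N\alpha_i)$, and so it is the unique minimizer. There are only finitely many such polytopes.

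*Step 4: the spectrum converges.* Let $s_k\in\mathbb R^N$ be the ordered spectrum of $M_k$, and let $s$ be that of a limit point from Step 1. Choose a closed ball $\Omega$ around $s$ which consists of positive vectors and contains no other spectrum of a soliton.

Along any subsequence with $s_k\in\Omega$, Step 2 shows that both $s_k$ and $s_{k+1}$ converge to $s$. So for large $k$, $s_k\in\Omega$ implies $s_{k+1}\in\Omega$. It follows that $s_k\to s$. Step 2 now applies to every limit point, and it also gives $M_{k+1}-M_k\to0$. ∎

From now on $\Lambda$ is as in Proposition 3.2. We write

$$\mu_s=e^{-2\lambda_s},\qquad\theta_s=\mu_s/N,\qquad\theta=N^{-1}e^{-2\Lambda}.$$

Thus $\mu_1<\dots<\mu_r$, $\ \sum n_s\theta_s=1$, and $S_\infty=\sum n_s\theta_s\log\mu_s$.

**Theorem 3.3.** *Under (H1) and (H2), assertions (1)–(3) of Theorem 1.1 hold for every nondegenerate $x\in\mathcal C$.*

*Proof.* By (2.1) and Corollary 2.3, every limit point of $\kappa_k^{-1}x_k$ lies in $\overline{L\bar x}$ and has $\rho=\theta$. By Theorem 2.4, these points lie in a single orbit $(K\cap L)x_\infty$. This proves convergence modulo $K$. Theorem 2.4 also gives assertion (3).

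Corollary 2.3 provides the filtration $\mathcal F_\infty$, which is defined by $2C_0^{-1}\Lambda C_0$. The points $\bar x$ and $x_\infty$ belong to the same eigenspace of $\Lambda$ in $V$. So by (2.4),

$$w(x,\mathcal F_\infty)=w(x_\infty,2\Lambda)=\operatorname{tr}(2\theta\Lambda)=-S_\infty .$$

Since $\operatorname{tr}e^{-2\Lambda}=N$, we get $h(x,\mathcal F_\infty)=S_\infty$.

Now take any filtration $\mathcal F$ and any $\gamma\in G$. Let $\xi$ be the Hermitian matrix defining $\gamma\mathcal F$, and let $\rho=\rho(\gamma x)$. By (2.4) and the Gibbs inequality $-\operatorname{tr}(\rho\xi)-\operatorname{tr}(\rho\log\rho)\le\log\operatorname{tr}e^{-\xi}$, we have

$$h(x,\mathcal F)\le S(\gamma x).$$

Hence $\max h=\inf S=S_\infty$.

Uniqueness of the maximizer follows as in [Ke]. Any two filtrations are diagonal in a common basis. On matrices diagonal in that basis, $w$ is convex, and $\log\sum e^{-\xi_i}$ is strictly convex modulo scalars. So two maximizers differ by a shift.

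In particular, replacing $x$ by $\gamma x$ replaces $\mathcal F_\infty$ by $\gamma\mathcal F_\infty$, and leaves $\Lambda$ and $L\bar x$ unchanged. By Theorem 2.4 it also leaves $Kx_\infty$ unchanged.

Finally, if $x$ is semistable then Jensen's inequality gives $h\le0$, so $S_\infty=0$ and $M(x_\infty)=I$. Conversely, if $S_\infty=0$ then $h\le0$. Applying this to $\varepsilon\xi$ and letting $\varepsilon\downarrow0$ gives $w(x,\xi)\ge N^{-1}\operatorname{tr}\xi$. ∎

Now that the flag $E=E_1\supset\dots\supset E_r\supset0$ is available, we can obtain rates. An inner product $H$ induces an inner product $H^{(s)}$ on $E_s/E_{s+1}$. Define

$$\beta(H)=\sum_s\theta_s\log\frac{\det H^{(s)}}{\det I^{(s)}},\qquad C=\sup_{H>0}\big(\beta(H)-u_x(H)\big),\qquad\Psi=\frac C{\theta_1}. \tag{3.2}$$

Let $Z_{k,s}$ be the span of orthonormal eigenvectors of $H_k$ for its $\dim E_s$ smallest eigenvalues.

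**Proposition 3.4.** *The constant $C$ is finite, and $S_k-S_\infty\le C/k$. For $s\ge2$ and every unit vector $z\in E_s$,*

$$\operatorname{dist}(z,Z_{k,s})^2\le\Big(\frac{\mu_{s-1}}{\mu_s}\Big)^k\exp\big(2\Psi+2\sqrt{2k\Psi}\big). \tag{3.3}$$

For the classical Sinkhorn iteration in the scalable case, a bound of the form $C/k$ is due to Léger [Le].

*Proof.* Acting by $K$, we may assume $E_s=U_s\oplus\dots\oplus U_r$. Let $x=[v]$, and let $\bar v$ be the top $\Lambda$-component of $v$, so that $[\bar v]\in L\bar x$. Write $H=p^*p$ with $p$ preserving the flag, and let $p_0\in L$ be its block diagonal part. The top component of $pv$ is $p_0\bar v$.

Write $p_0=\kappa'e^{\xi/2}\kappa$, with $\kappa,\kappa'\in K\cap L$ and $\xi$ diagonal. Then $\beta(H)=\langle\theta,\xi\rangle$, and

$$|pv|^2\ge|p_0\bar v|^2=\sum_\alpha e^{D\langle\alpha,\xi\rangle}|(\kappa\bar v)_\alpha|^2 .$$

By Theorem 2.4(3) and the compactness of $K\cap L$, there is $c>0$, independent of $\kappa$, such that $\theta$ lies in the convex hull of those $\alpha$ with $|(\kappa\bar v)_\alpha|^2\ge c$. Hence $|pv|^2\ge ce^{D\beta(H)}$, and $C<\infty$.

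Next we compute the change of $\beta$ in one step. Split the flag $g_kE_\bullet$ orthogonally, and let $M_k^\flat$ act by $\mu_s$ on the $s$-th summand. Write $M_k=qq^*$ with $q$ preserving this flag. Let $q_s$ be the diagonal blocks of $q$, and let $q'$ be its off-diagonal part. Since $H_{k+1}=g_k^*M_k^{-1}g_k$,

$$\delta_k:=\beta(H_{k+1})-\beta(H_k)+S_\infty=-\sum_s\theta_s\log\det(q_sq_s^*/\mu_s).$$

Put $\psi(y)=y-1-\log y\geq0$. Adding the identity $\operatorname{tr}(qq^*)-\sum n_s\mu_s=0$, we obtain, with Hilbert–Schmidt norms,

$$N\delta_k=\sum_s\mu_s\operatorname{tr}\psi(q_sq_s^*/\mu_s)+|q'|^2\ \ge0. \tag{3.4}$$

Combining (3.1) with $u_x\ge\beta-C$ gives

$$\sum_{j=1}^k(S_j-S_\infty)+\sum_{j<k}\delta_j\le C. \tag{3.5}$$

Since $S_j$ decreases, this proves the first estimate.

For the second, let $Y_k=(M_k^\flat)^{-1/2}M_k(M_k^\flat)^{-1/2}$. By (3.4),

$$\operatorname{tr}\psi(Y_k)=\sum_s\operatorname{tr}\psi(q_sq_s^*/\mu_s)+|(M_k^\flat)^{-1/2}q'|^2\le\delta_k/\theta_1 .$$

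Let $\eta_k$ be the operator norm of $\log Y_k$. We have $|\log y|\le\psi(y)+\sqrt{2\psi(y)}$ for all $y>0$. So (3.5) and the Cauchy–Schwarz inequality give

$$\sum_{j<k}\eta_j\le\eta:=\Psi+\sqrt{2k\Psi}.$$

Now $e^{-\eta_j}(M_j^\flat)^{-1}\le M_j^{-1}\le e^{\eta_j}(M_j^\flat)^{-1}$. Hence $H_{j+1}\le e^{\eta_j}\mu_s^{-1}H_j$ on $E_s$, and $H_{j+1}\ge e^{-\eta_j}\mu_{s-1}^{-1}H_j$ for the induced inner products on $E/E_s$. Multiplying these inequalities gives

$$H_k\le e^\eta\mu_s^{-k}\ \text{ on }E_s,\qquad H_k\ge e^{-\eta}\mu_{s-1}^{-k}\ \text{ on }E_s^\perp .$$

By the min–max principle, the eigenvalues of $H_k$ on $Z_{k,s}^\perp$ are at least $e^{-\eta}\mu_{s-1}^{-k}$. Comparing with the upper bound for $z^*H_kz$ proves (3.3). ∎

### 3.2 The iteration on projective cycles

We now prove Theorem 1.1. Let $\mathcal C$ be the Chow variety of effective $n$-cycles of degree $d$. A Chow form is a polynomial on $(E^*)^{n+1}$ of degree $d$ in each variable, so $D=(n+1)d$. Define $\log\|v\|$ to be the average of $\log|v|$ over the product of the unit spheres. This Mahler measure is continuous, $K$-invariant, and positive on nonzero polynomials.

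Put $\varphi_H=\log(z^*Hz/|z|^2)$ and $\omega_H=\omega+\frac{i}{2\pi}\partial\bar\partial\varphi_H$. We use the known identity between the Chow norm and the Aubin–Mabuchi energy ([BGS, §4.3], [Zh]): for every effective cycle $X$,

$$u_X(H)=\frac1{(n+1)d}\sum_{j=0}^n\int_X\varphi_H\,\omega^j\wedge\omega_H^{n-j}. \tag{3.6}$$

Integrations by parts below are carried out on resolutions of the components of $X$.

**Proposition 3.5.** *Hypotheses (H1) and (H2) hold with $\rho=M/N$, where $M$ is given by (1.1).*

*Proof.* The map $M$ is continuous, because convergence in the Chow variety implies convergence as currents.

Differentiating (3.6) along $H=e^{t\xi}$ gives $f'(t)=d^{-1}\int_X\dot\varphi_t\,\omega_t^n$, so $f'(0)=\operatorname{tr}(\rho(X)\xi)$. At $t=0$ we have $\dot\varphi=z^*\xi z/|z|^2$. On projective space,

$$\ddot\varphi=\frac{z^*\xi^2z}{|z|^2}-\dot\varphi^2=|\partial\dot\varphi|^2,$$

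where lengths are taken with respect to $2\pi\omega$. A second differentiation and an integration by parts give

$$f''(0)=\frac1d\int_X\big(|\partial\dot\varphi|^2-|\partial(\dot\varphi|_X)|^2\big)\,\omega^n .$$

The integrand is the squared length of the component normal to $X$ of the vector field generated by $\xi$. The same formula holds at time $t$, with $X$ replaced by $e^{t\xi/2}X$. So $f$ is convex. If $f''$ vanishes somewhere, the vector field is tangent to every component, and $\xi$ fixes $X$. This proves (H1).

Hypothesis (H2) is the inequality behind the convergence proofs in [Do, Sa]. Integration by parts shows that each integral in (3.6) is at most $\int_X\varphi_H\,\omega^n$. Jensen's inequality then gives

$$u_X(H)\le\frac1d\int_X\varphi_H\,\omega^n\le\log\Big(\frac1d\int_X\frac{z^*Hz}{|z|^2}\,\omega^n\Big)=\log\operatorname{tr}(\rho(X)H).\qquad∎$$

A cycle is nondegenerate exactly when its support spans. So Theorem 1.1 follows from Theorem 3.3 and Proposition 3.4. In terms of stability, there are three cases.

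- If $X$ is Chow polystable, the limit is a balanced embedding of $X$.
- If $X$ is Chow semistable but not polystable, the limit is a balanced embedding of its polystable degeneration.
- If $X$ is Chow unstable, the limit is a soliton which is not balanced, and $\mathcal F_\infty$ destabilizes $X$.

*Proof of Corollary 1.3.* The iteration starting from $\gamma X$ is constant. By Theorem 1.1(1), there are $\kappa_k'\in K$ with $\kappa_k'g_kX\to\gamma X$. An orbit of an algebraic group is locally closed, so it is homeomorphic to the quotient by the stabilizer. Hence $\kappa_k'g_k\tau_k\to\gamma$ for suitable $\tau_k$ in the stabilizer of $X$. ∎

We have not proved that the unitary transformations in Theorem 1.1 can be omitted.

**Question 3.6.** *Does the sequence $T^k(X)$ itself converge in the Chow variety?*

## 4. The Sinkhorn iteration and stability

Let $F=\mathbb C^p$, and let $A=(A_1,\dots,A_m)$ be linear maps from $F$ to $E$. Assume that $\sum A_i^*A_i$ and $\sum A_iA_i^*$ are positive definite. This is exactly the condition for the following iteration to be defined. Start from $A_i^{(0)}=A_i(\sum_j A_j^*A_j)^{-1/2}$, and put

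$$Q_k=\sum_jA_j^{(k)}A_j^{(k)*},\qquad\hat A_i^{(k)}=Q_k^{-1/2}A_i^{(k)},\qquad A_i^{(k+1)}=\hat A_i^{(k)}\Big(\sum_j\hat A_j^{(k)*}\hat A_j^{(k)}\Big)^{-1/2}.$$

Let $G_k=Q_{k-1}^{-1/2}\cdots Q_0^{-1/2}$ be the accumulated left scaling.

A *subrepresentation* is a pair of subspaces $(F',E')$ with $A_iF'\subset E'$ for all $i$. The tuple is *semistable* if $N\dim F'\le p\dim E'$ for all such pairs. The Harder–Narasimhan filtration is the unique chain of subrepresentations

$$(F,E)=(F_1,E_1)\supset\dots\supset(F_r,E_r)\supset0$$

whose successive quotients, of dimensions $(p_s,n_s)$, are semistable with strictly increasing slopes $\sigma_s=p_s/n_s$.

**Theorem 4.1.**

1. *The tuples $A^{(k)}$ and $\hat A^{(k)}$ converge. The limit $A^\infty$ of $A^{(k)}$ is an orthogonal direct sum of blocks of size $n_s\times p_s$. On the $s$-th block,*
$$\textstyle\sum_iA_i^{\infty*}A_i^\infty=I,\qquad\sum_iA_i^\infty A_i^{\infty*}=\sigma_sI.$$
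*This block is isomorphic to the direct sum of the Jordan–Hölder factors of the $s$-th Harder–Narasimhan quotient.*
2. *For $z\in E_s\setminus E_{s+1}$, we have $|G_kz|^{2/k}\to1/\sigma_s$.*
3. *Suppose the $A_i$ have integer entries of absolute value at most $R$, and let $\nu=\max(N,p)$. If $0<\varepsilon<1$ and*
$$k\ge240\,\nu^6\log(m\nu R)+8\,\nu^2\log(1/\varepsilon),$$
*then, for every $s$, each unit vector of $E_s$ lies within distance $\varepsilon$ of the span of the $\dim E_s$ lowest eigenvectors of $G_k^*G_k$.*

*Proof.* **Reduction to Section 3.1.** View $A$ as an injective map $F\to E^m$, and let $x$ be its image. This is a point of the Grassmannian $\mathcal C\subset\mathbb P(\bigwedge^pE^m)$. Take $D=p$ and the standard Hermitian norm. If $\sum A_i^*A_i=I$, then

$$u_x(H)=\frac1p\log\det\sum_iA_i^*HA_i,\qquad\rho(x)=\frac1p\sum_iA_iA_i^*.$$

Hypothesis (H1) holds because $p\,u_x(e^{t\xi})$ is the logarithm of a positive sum of exponentials. Hypothesis (H2) is the inequality between the geometric and arithmetic means.

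The point $x$ is nondegenerate, and the image of $A^{(k)}$ is $x_k=T^kx$. Moreover $Q_k=(p/N)M_k$, so $G_k=(N/p)^{k/2}g_k$.

**Identification of the limit.** For the moment let $E_\bullet$ denote the flag given by Corollary 2.3, and put

$$F_s=\{f\in F:A_if\in E_s\text{ for all }i\},\qquad p_s=\dim F_s/F_{s+1}.$$

Then $\bar x$ is the direct sum of the images of the induced tuples $\bar A^{s}\colon F_s/F_{s+1}\to(E_s/E_{s+1})^m$. Since $x_\infty\in\overline{L\bar x}$, it is a direct sum of subspaces of $U_s^m$ of dimensions $p_s$. The equation $\rho(x_\infty)=\theta$ says that $\sum A_i^\infty A_i^{\infty*}=p\theta_sI$ on the $s$-th block. Taking traces gives

$$p\theta_s=p_s/n_s. \tag{4.1}$$

If $(F',E')$ is a subrepresentation of this block, then

$$\dim F'=\sum_i\big|A_i^\infty|_{F'}\big|^2\le\operatorname{tr}\Big(\sum_iA_i^\infty A_i^{\infty*}\Big)\Big|_{E'}=\frac{p_s}{n_s}\dim E'.$$

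So the block is semistable. Semistability is an open condition, so $\bar A^s$ is semistable too. By (4.1) the slopes increase strictly. Hence $(F_\bullet,E_\bullet)$ is the Harder–Narasimhan filtration, and (2) follows from Corollary 2.3.

By King's theorem [Ki], a tuple for which both sums are scalar is polystable, and the polystable point in the orbit closure of a semistable tuple is the sum of its Jordan–Hölder factors. This gives the description in (1).

**Convergence of the tuples.** The norm is now Hermitian, so $S$ is real analytic where $M>0$. We can therefore remove the unitary ambiguity by the usual Łojasiewicz argument [AMA].

Let $\xi_k=\log M_k$, which is bounded by Proposition 3.2. Let $a_k$ be the length at $x_k$ of the vector field generated by $\xi_k$. The gradient of $x\mapsto\operatorname{tr}(\rho(x)\xi)$ is a fixed multiple of the vector field generated by $\xi$, and $dS=\operatorname{tr}(d\rho\,\log M)$. So $|\nabla S(x_k)|$ is a fixed multiple of $a_k$.

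Similarly, for $f(t)=u_{x_k}(e^{t\xi_k})$, the number $f''(t)$ is a fixed multiple of the squared length of that field at $e^{t\xi_k/2}x_k$. A flow preserves its own vector field, so this length is uniformly comparable to $a_k$ for $t\in[-1,0]$. Thus

$$S_k-S_{k+1}\ge S_k-\Delta_k=\int_{-1}^0(1+t)f''(t)\,dt\ge c\,a_k^2 .$$

Near the compact set of limit points, the Łojasiewicz inequality gives $a_k\ge c'(S_k-S_\infty)^{1-\vartheta}$ for some $\vartheta\in(0,1)$. By the concavity of $t^\vartheta$, for large $k$ we get

$$(S_k-S_\infty)^\vartheta-(S_{k+1}-S_\infty)^\vartheta\ge c''a_k .$$

Hence $\sum a_k<\infty$.

Regard $A^{(k)}$ as an isometric embedding $F\to E^m$, and let $\Pi$ be the orthogonal projection onto its image. Then $a_k$ is comparable to $|[\Pi,\xi_k]|$, so $[\Pi,M_k^{-1/2}]=O(a_k)$. Therefore

$$M_k^{-1/2}A^{(k)}=A^{(k)}P_k+O(a_k),\qquad P_k=A^{(k)*}M_k^{-1/2}A^{(k)},$$

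where $P_k$ is positive definite and uniformly bounded above and below. The isometric factor in the polar decomposition of the left side is $A^{(k+1)}$, and that of $A^{(k)}P_k$ is $A^{(k)}$. So $A^{(k+1)}-A^{(k)}=O(a_k)$. Thus $A^{(k)}$ converges, and so do $Q_k$ and $\hat A^{(k)}$. This proves (1).

**The number of steps.** We bound the constant $C$ in (3.2). We use the capacity estimate of [GGOW]: for a semistable tuple of integer $b\times b$ matrices $Y_i$ and every $H>0$,

$$\det\sum_iY_i^*HY_i\ge b^{-2b}\det H. \tag{4.2}$$

By uniqueness, the Harder–Narasimhan filtration is invariant under all field automorphisms of $\mathbb C$, so it is defined over $\mathbb Q$. Choose bases of $\mathbb Z^p$ and $\mathbb Z^N$ adapted to it, and compute all determinants in these bases. The tuples $\bar A^s$ then consist of integer matrices.

Tensor each $\bar A_i^s$ with all matrix units $\mathbb C^{n_s}\to\mathbb C^{p_s}$. This gives a square integer tuple of size $n_sp_s$, which is again semistable. Indeed, given a subspace $W$ of the source, let $F'$ be the smallest subspace with $W\subset F'\otimes\mathbb C^{n_s}$. The images of $W$ span $(\sum_i\bar A_i^sF')\otimes\mathbb C^{p_s}$, whose dimension is at least $n_s\dim F'\geq\dim W$.

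Applying (4.2) to $H^{(s)}\otimes I$ gives

$$\log\det\sum_i\bar A_i^{s*}H^{(s)}\bar A_i^s\ge\sigma_s\log\det H^{(s)}-5p_s\log\nu .$$

The inner product induced by $\sum A_i^*HA_i$ on $F_s/F_{s+1}$ dominates the one on the left. Summing over $s$ and using (4.1), we obtain

$$\frac1p\log\det\sum_iA_i^*HA_i\ \ge\ \beta(H)+\sum_s\theta_s\log\det I^{(s)}-5\log\nu .$$

With $\theta_0=0$, the middle term equals $\sum_s(\theta_s-\theta_{s-1})\log\det(I|_{E_s})$. This is nonnegative, because the $\theta_s$ increase and each $\det(I|_{E_s})$ is the Gram determinant of an integer lattice. Also $p^{-1}\log\det\sum A_i^*A_i\le\log(mNR^2)$. Hence

$$C\le6\log(m\nu R).$$

By (4.1) we have $\theta_1\ge\nu^{-2}$, so $\Psi\le\nu^2C$. Also $\mu_s/\mu_{s-1}=\sigma_s/\sigma_{s-1}\ge1+\nu^{-2}\ge e^{\gamma}$, where $\gamma=1/(2\nu^2)$. Since $2\sqrt{2k\Psi}\le k\gamma/2+4\Psi/\gamma$, the right side of (3.3) is at most

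$$\exp\Big(-\frac k{4\nu^2}+10\,\nu^4C\Big).$$

This is at most $\varepsilon^2$ for the stated values of $k$, which proves (3). ∎

We close with three remarks.

1. If some slope exceeds one, let $s$ be the first index with $\sigma_s>1$. Then $F_s$ is the smallest subspace maximizing $\dim F'-\dim\sum_iA_iF'$, and it is determined by $E_s$. So the unmodified algorithm approximates a certificate of rank deficiency.
2. Theorem 4.1(3) counts iterations in exact arithmetic. We have not analysed rounding errors.
3. The argument does not cover cyclic scaling of tensors along three or more factors. It uses the fact that one of the two normalizations can be absorbed by passing to the Grassmannian.

## References

[Aa] E. Aas, *Limit points of the iterative scaling procedure*, Ann. Oper. Res. 215 (2014).

[AMA] P.-A. Absil, R. Mahony, B. Andrews, *Convergence of the iterates of descent methods for analytic cost functions*, SIAM J. Optim. 16 (2005).

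[BGS] J.-B. Bost, H. Gillet, C. Soulé, *Heights of projective varieties and positive Green forms*, J. Amer. Math. Soc. 7 (1994).

[CSW] X. Chen, S. Sun, B. Wang, *Kähler–Ricci flow, Kähler–Einstein metric, and K-stability*, Geom. Topol. 22 (2018).

[Do] S. Donaldson, *Some numerical results in complex differential geometry*, Pure Appl. Math. Q. 5 (2009).

[DS] S. Donaldson, S. Sun, *Gromov–Hausdorff limits of Kähler manifolds and algebraic geometry, II*, J. Differential Geom. 107 (2017).

[DSz] R. Dervan, G. Székelyhidi, *The Kähler–Ricci flow and optimal degenerations*, J. Differential Geom. 116 (2020).

[FSG] C. Franks, T. Soma, M. Goemans, *Shrunk subspaces via operator Sinkhorn iteration*, SODA 2023.

[GGOW] A. Garg, L. Gurvits, R. Oliveira, A. Wigderson, *Operator scaling: theory and applications*, Found. Comput. Math. 20 (2020).

[GO] A. Garg, R. Oliveira, *Recent progress on scaling algorithms and applications*, Bull. EATCS 125 (2018).

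[GR] C. Gietl, F. Reffel, *Accumulation points of the iterative proportional fitting procedure*, Metrika 76 (2013).

[GRS] V. Georgoulas, J. Robbin, D. Salamon, *The moment-weight inequality and the Hilbert–Mumford criterion*, Lecture Notes in Math. 2297, Springer, 2021.

[Gu] L. Gurvits, *Classical complexity and quantum entanglement*, J. Comput. System Sci. 69 (2004).

[He] W. He, *Kähler–Ricci soliton and H-functional*, Asian J. Math. 20 (2016).

[HHS] K. Hayashi, H. Hirai, K. Sakabe, *Finding Hall blockers by matrix scaling*, Math. Oper. Res. 49 (2024).

[Hi] T. Hisamoto, *Quantization of the Kähler–Ricci flow and optimal destabilizer for a Fano manifold*, preprint, 2024.

[HS] H. Hirai, K. Sakabe, *Gradient descent for unbounded convex functions on Hadamard manifolds and its applications to scaling problems*, FOCS 2024.

[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

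[Ki] A. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).

[La] S. T. Lam, *Semistability and asymptotics of geometric flows*, arXiv:2606.09235.

[Le] F. Léger, *A gradient descent perspective on Sinkhorn*, Appl. Math. Optim. 84 (2021).

[Lu] H. Luo, *Geometric criterion for Gieseker–Mumford stability of polarized manifolds*, J. Differential Geom. 49 (1998).

[MFK] D. Mumford, J. Fogarty, F. Kirwan, *Geometric invariant theory*, 3rd ed., Springer, 1994.

[Sa] Y. Sano, *Numerical algorithm for finding balanced metrics*, Osaka J. Math. 43 (2006).

[Se] R. Seyyedali, *Numerical algorithm for finding balanced metrics on polarized manifolds*, arXiv:2611.34342.

[ST] Y. Sano, C. Tipler, *Extremal metrics and lower bound of the modified K-energy*, J. Eur. Math. Soc. 17 (2015).

[Zh] S. Zhang, *Heights and reductions of semi-stable varieties*, Compositio Math. 104 (1996).
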